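\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tc}{t_{\mathrm{crit}}}
\newcommand{\tred}{t_{\mathrm{red}}}
\newcommand{\eps}{\varepsilon}

\title{Discrete triangle reflection groups in the Barbot component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the discrete and faithful representations of a compact hyperbolic triangle reflection group in the Barbot component of $\SL(3,\R)$. They are exactly those for which the product of the three generators has real eigenvalues, or equivalently the limits of Anosov representations. This answers a question of Lee, Lee and Stecker on every component that contains an Anosov representation. Along the way we find Zariski dense Anosov subgroups of $\SL(3,\R)$ that are not tempered.
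\end{abstract}

\tableofcontents

\section{Introduction}

The Anosov property is a robust way to prove that a subgroup of a higher rank Lie group is discrete. There are far fewer ways to prove that a subgroup is not discrete. We study this problem for the triangle reflection groups
\[\Gamma=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=(s_2s_3)^{p_1}=(s_3s_1)^{p_2}=(s_1s_2)^{p_3}=1\rangle,\]
where the $p_k$ are finite and $\sum 1/p_k<1$.

Lee, Lee and Stecker \cite[Theorem 1.2]{LLS} classified the Anosov representations of $\Gamma$ into $\SL(3,\R)$. These fill the Hitchin component. When all $p_k$ are odd, they also fill the part of the \emph{Barbot component} on which the Coxeter element $\kappa=s_1s_2s_3$ has distinct real eigenvalues. There are no others. The three authors then asked the following \cite[Question 1.1]{LLS}.

\begin{Ques}\label{ques}
Do the discrete and faithful representations $\Gamma\to\SL(3,\R)$ form exactly the closure of the set of Anosov representations?
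\end{Ques}

\subsection{Discreteness in higher rank}

The model for this question is the conjecture of Goldman and Parker \cite{GP} on complex hyperbolic ideal triangle groups, proved by Schwartz \cite{Sch1}. There the Coxeter element becomes elliptic past the critical parameter, which immediately rules out being discrete and faithful. An elliptic element also detects the boundary of a component of discrete and faithful representations of the modular group in \cite{Sch2}.

In the Barbot component the Coxeter element behaves differently. Past the critical parameter it has non-real eigenvalues, but their modulus is not $1$, so it still generates an infinite discrete group. Nor is there a general principle to appeal to. Other hyperbolic groups have discrete and faithful representations that are not limits of Anosov ones \cite{Bar,CLP,Tso}.

\subsection{Results}

Our main theorem upgrades the classification of \cite{LLS} in the Barbot component from Anosov representations to discrete and faithful ones.

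\begin{Thm}\label{thm:main}
Let $p_1,p_2,p_3$ be odd and let $\rho\colon\Gamma\to\SL(3,\R)$ lie in the Barbot component. The following are equivalent:
\begin{enumerate}
\item $\rho$ is discrete and faithful;
\item $\rho$ is a limit of Anosov representations;
\item all eigenvalues of $\rho(s_1s_2s_3)$ are real.
\end{enumerate}
Thus Question \ref{ques} has a positive answer on every component that contains an Anosov representation.
\end{Thm}

The new implication is (i)$\Rightarrow$(iii). It follows from two conflicting bounds on a growth rate. Put $N(g)=\|g\|\,\|g^{-1}\|$, using operator norms. Fix $o\in\bH^2$, write $|\gamma|=d(o,\gamma o)$, and define
\[\delta(\rho)=\sup_{C>0}\ \limsup_{R\to\infty}\frac{\log\#\{\gamma\in\Gamma : N(\rho(\gamma))\le R,\ |\gamma|\le C\log R\}}{\log R}.\]
The Barbot component is a family $(\rho_t)_{t>0}$. The Coxeter element has non-real eigenvalues for $\tc^{-1}<t<\tc$, and $\rho_t$ is reducible for $t=\tred^{\pm1}$, where $1<\tc<\tred$.

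\begin{Thm}\label{thm:lower}
If $\tred^{-1}<t<\tred$, then $\delta(\rho_t)>1$.
\end{Thm}

Call a matrix \emph{irrational} if it has an eigenvalue whose argument is not in $\pi\mathbb Q$.

\begin{Thm}\label{thm:upper}
Let $\Gamma$ be any cocompact discrete group of isometries of $\bH^2$. Let $\rho\colon\Gamma\to\SL(3,\R)$ be discrete and faithful with Zariski dense image. If $\rho(\Gamma)$ contains an irrational matrix, then $\delta(\rho)\le1$.
\end{Thm}

Theorem \ref{thm:lower} also applies to some Anosov representations. Kim, Minsky and Oh \cite{KMO} conjectured that Borel Anosov subgroups of higher rank groups are tempered. Lutsko, Weich and Wolf \cite{LWW} proved this except for the root system $A_2$. The conjecture fails for $\SL(3,\R)$.

\begin{Cor}\label{cor:temp}
For $\tc<t<\tred$, the group $\rho_t(\Gamma)$ is Anosov and Zariski dense, and $L^2(\rho_t(\Gamma)\backslash\SL(3,\R))$ is not tempered.
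\end{Cor}

Zariski dense non-tempered subgroups of infinite covolume in $\SO(n,2)$ were found earlier by Fraczyk and Oh \cite{FO}.

\begin{Rem}
We do not settle Question \ref{ques} on the components without Anosov representations. There it asks whether any discrete and faithful representation exists. Our method gives no information when $\delta(\rho)\le1$.
\end{Rem}

\subsection{Overview}

In Section \ref{sec:barbot} we recall the Barbot component and find an irrational matrix in any potential counterexample to Theorem \ref{thm:main}.

Section \ref{sec:energy} proves Theorem \ref{thm:lower} using harmonic maps. It combines Hitchin's description of the critical points of the energy \cite{Hit} with an averaging argument in the style of Katok \cite{Kat}. Higgs bundles were used to study other deformations of Barbot representations in \cite{BD}.

The remaining sections prove Theorem \ref{thm:upper} by contradiction. Section \ref{sec:semigroup} extracts a free semigroup of almost maximal growth, following \cite{AMS}; compare \cite{Ske}. If $\delta>1$, its limit measures have dimension greater than $1$.

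Section \ref{sec:proj} deduces that all radial projections of these measures from a suitable region are absolutely continuous. The averaged estimate there is a variant of Orponen's radial projection theorem \cite{Orp}. Passing from typical projections to all projections by renormalization is an idea from \cite{FK}. See \cite{JS} for related results on self-similar measures.

In Section \ref{sec:fold} the irrational matrix rotates one projection until it overlaps another. This produces many products of unexpectedly small norm, and iterating contradicts the definition of $\delta$. The scheme is modelled on the renormalization of intersections of Cantor sets \cite{MY}. Irrational matrices were used in \cite{DH} to produce large limit sets. Theorem \ref{thm:main} is proved at the end of Section \ref{sec:fold}.

\section{The Barbot component}\label{sec:barbot}

\subsection{Parameters}

Let $p_1,p_2,p_3$ be odd and put $c_k=2\sin\frac{\pi}{2p_k}\in(0,1]$. For $t>0$, let $\alpha_i$ be the $i$-th row of the Cartan matrix
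\[(a_{ij})=\begin{pmatrix}2&-c_3&-c_2\\-c_3&2&-tc_1\\-c_2&-t^{-1}c_1&2\end{pmatrix},\]
and set $\rho_t(s_i)=e_i\otimes\alpha_i-1$. The Barbot component consists of the representations having the character of some $\rho_t$. We write
\begin{align*}
x&=\tr\rho_t(\kappa)=3-c_1^2-c_2^2-c_3^2-t\,c_1c_2c_3,\\
y&=\tr\rho_t(\kappa^{-1})=3-c_1^2-c_2^2-c_3^2-t^{-1}c_1c_2c_3.
\end{align*}

\begin{Fact}[{\cite[Theorem 1.2 and Sections 2, 6]{LLS}}]\label{fact}
There are numbers $1<\tc<\tred$ with the following properties.
\begin{enumerate}
\item $\rho_t(\kappa)$ has non-real eigenvalues if and only if $\tc^{-1}<t<\tc$. Representations with parameter outside $[\tc^{-1},\tc]$ are Anosov.
\item The Cartan matrix has determinant $x+y+2$. This vanishes if and only if $\rho_t$ is reducible, and if and only if $t=\tred^{\pm1}$. For all other $t$, the character determines the conjugacy class.
\item $\rho_{\tred}$ has the character of $\rho_{\mathrm{red}}=\rho_0\oplus\det\rho_0$, where $\rho_0\colon\Gamma\to\SL^\pm(2,\R)$ lifts the action on $\bH^2$.
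\item The dual representation $\rho_t^{-T}$ has the character of $\rho_{1/t}$.
\item Limits of Anosov representations are discrete and faithful.
\end{enumerate}
\end{Fact}

Permuting the generators cyclically changes neither $t$ nor the conjugacy class of $\kappa$. So we assume $p_1\ge5$. Then $c_1^2+c_1\le1$, and therefore
\begin{equation}\label{eq:y}
0\le y<3\quad\text{for }t\ge1,\qquad y>0\quad\text{for }t>1.
\end{equation}

\begin{Lem}\label{lem:zariski}
If $1<t<\tred$ and $\rho_t$ is faithful, then its image is Zariski dense.
\end{Lem}

\begin{proof}
The identity component $H$ of the Zariski closure is not abelian. Since $\rho_t$ is irreducible and $3$ is prime, Clifford's theorem shows that $H$ acts irreducibly. So $H$ is $\SL_3$ or the special orthogonal group of a quadratic form. In the second case $\rho_t(\Gamma)$ preserves that form. Then $x=y$, that is, $t=1$.
\end{proof}

\subsection{Finding an irrational matrix}

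\begin{Prop}\label{prop:irr}
Suppose that $1\le t<\tc$ and that $\rho_t$ is discrete and faithful. Then $t>1$, and $\rho_t(\Gamma)$ contains an irrational matrix.
\end{Prop}

\begin{proof}
We omit $\rho_t$ from the notation.

\emph{Step 1: bounds on the eigenvalues of $\kappa$.} The product of the involutions $s_1$ and $s_3s_2s_3$ has eigenvalue $1$ and trace $q-1$, where
\[q=(a_{32}a_{13}-a_{12})(a_{31}a_{23}-a_{21})=c_3^2+c_1^2c_2^2+(t+t^{-1})c_1c_2c_3>0.\]
This product has infinite order in $\Gamma$. Indeed, in the Fuchsian representation the same formula holds with $t=1$ and $2\cos\frac\pi{p_k}$ in place of $c_k$, and gives a value greater than $4$. If $q<4$, the product would generate a relatively compact group. Hence $q\ge4$, which gives
\[x\le-1-c_1^2-c_2^2+c_1^2c_2^2+t^{-1}c_1c_2c_3\le-1.\]
By \eqref{eq:y} we have $x\ne y$, so $t>1$.

The characteristic polynomial $X^3-xX^2+yX-1$ of $\kappa$ is negative at $0$ and positive at $1$. It therefore factors as
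\[(X-\zeta)(X^2+nX+\zeta^{-1}),\qquad 0<\zeta<1,\quad n^2\zeta<4,\]
with $x=\zeta-n$ and $y=\zeta^{-1}-n\zeta$. The inequalities $x\le-1$ and $0<y<3$ become
\begin{equation}\label{eq:n}
1+\zeta\le n<\zeta^{-2},\qquad \zeta^{-1}<3+n\zeta.
\end{equation}
In particular $\zeta^2(1+\zeta)<1$, so $\zeta<0.76$ and $\zeta^2<0.6$. Put $g=1-c_1^2$, so that $0.6<g<1$.

\emph{Step 2: an elliptic compression.} Let $\Pi'$ be the spectral projection of $\kappa$ for the eigenvalue $\zeta$, and let $\Pi=1-\Pi'$. On the plane $\Pi\R^3$, let $K$ be the restriction of $\kappa$ and let $B$ be that of $\Pi s_1$. We have
\[\Pi'=\frac{\kappa+n+\zeta^{-1}\kappa^{-1}}{\zeta+\zeta^{-2}+n},\qquad \tr s_1=-1,\qquad \tr(\kappa^{\pm1}s_1)=\tr(s_2s_3)=-g.\]
Hence
\[D:=-\tr(\Pi's_1)=\frac{g(1+\zeta^{-1})+n}{k(1+\zeta^{-1})+n},\qquad\text{where } k=\zeta-1+\zeta^{-1}\ge1.\]
It follows that $g/k<D<1$ and that $D$ increases with $n$. Using $n<\zeta^{-2}$ and $\zeta<g(2-\zeta^2)$, we get
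\[D\zeta<\frac{g\zeta^3+g\zeta^2+\zeta}{\zeta^3+2}<g.\]
So $\Xi:=(1-D)(g-D\zeta)/D$ is positive. By \eqref{eq:n} and $g>\zeta^2$,
\[\Xi<\frac gD-g<k-g<(1+\zeta)(2-\zeta)+n\zeta\le2n.\]

The map $B+1$ has rank at most one and $\tr B=D-1$, so $B$ has eigenvalues $-1$ and $D$. Also $\tr(KB)=D\zeta-g$. The Cayley--Hamilton identity $B^2=(D-1)B+D$ gives $\tr(BKB)=D(\Xi-n)$, while $\det(BKB)=D^2/\zeta$. Since $0<\Xi<2n$,
\begin{equation}\label{eq:angles}
\frac{\tr(BKB)^2}{\det(BKB)}=(\Xi-n)^2\zeta<n^2\zeta=\frac{(\tr K)^2}{\det K}<4.
\end{equation}
Thus $BKB$ has non-real eigenvalues. Their ratio $\omega$ is not a ratio of the eigenvalues of $K$.

\emph{Step 3: conclusion.} Suppose that no matrix in the image is irrational. Then $K^m$ is a positive scalar for some $m>0$. The element $\kappa^{mj}s_1\kappa^{mj+1}s_1$ is a positive multiple of $G(z_j)$, where
\[G(z)=(\Pi+z\Pi')\,s_1\,(\Pi+z\Pi')\,\kappa s_1,\qquad z_j=\zeta^{3mj/2}\to0.\]
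The non-zero eigenvalues of $G(0)$ are those of $BKB$. So for large $j$, the matrix $G(z_j)$ has two non-real eigenvalues, with ratio $\omega_j\to\omega$.

The $\omega_j$ are roots of unity of degree at most $6$ over the finitely generated field containing the entries of $\rho_t(\Gamma)$. There are finitely many of these, so $\omega_j=\omega$ for large $j$. Having two eigenvalues with ratio $\omega$ is the vanishing of a resultant, which is a polynomial in $z$. Hence $G(1)=s_1\kappa s_1$ also has two eigenvalues with ratio $\omega$. Since $|\omega|=1$ and $\omega\neq1$, these are the eigenvalues of $K$. This contradicts \eqref{eq:angles}.
\end{proof}

\section{Energy and growth}\label{sec:energy}

Let $\mathbb X=\SL(3,\R)/\SO(3)$, with base point $x_0$. Scale the metric so that $u\mapsto\exp(uS)x_0$ has speed $(2\tr S^2)^{1/2}$ for traceless symmetric $S$. Then
\[\log N(g)\le d(x_0,gx_0),\]
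and the upper left copy of $\SL^\pm(2,\R)$ gives an isometric embedding of $\bH^2$, with curvature $-1$, into $\mathbb X$.

The \emph{energy} of a smooth $\rho$-equivariant map $f\colon\bH^2\to\mathbb X$ is the mean of $|df(v)|^2$ over $T^1\bH^2/\Gamma$. Let $e(\rho)$ be the infimum of these energies. It is invariant under conjugation. It is also upper semicontinuous, since an equivariant map can be deformed along with $\rho$ using a partition of unity. The embedding above shows that $e(\rho_{\mathrm{red}})\le1$.

\begin{Lem}\label{lem:katok}
If $e(\rho)<1$, then $\delta(\rho)>1$.
\end{Lem}

\begin{proof}
Choose $f$ for which the mean of $|df(v)|$ is $\theta<1$, and fix $\theta<\theta'<1$. Consider geodesic segments of length $T$ starting in a fundamental triangle $\Delta$. The Liouville measure is invariant under the geodesic flow, so their images under $f$ have mean length $\theta T$. A proportion at least $1-\theta/\theta'$ of the images thus have length at most $\theta'T$.

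The proportion of segments ending in a given tile $\gamma\Delta$ is $O(e^{-T})$. So there are at least $ce^T$ elements $\gamma$ with $|\gamma|\le T+O(1)$ and $\log N(\rho(\gamma))\le\theta'T+O(1)$. Hence $\delta(\rho)\ge1/\theta'$.
\end{proof}

\begin{Lem}\label{lem:crit}
On $(1,\tred)$, the function $e(t)=e(\rho_t)$ is smooth and has no critical point.
\end{Lem}

\begin{proof}
Let $\mathfrak g=\mathfrak{sl}_3(\R)$, with the adjoint action of $\rho_t$, and let $\mathrm{or}$ be the orientation character of $\Gamma$. A matrix commuting with all $\rho_t(s_i)$ has a real eigenspace, and a matrix anticommuting with them all has a kernel. These subspaces are invariant. So irreducibility gives
\[H^0(\Gamma,\mathfrak g)=H^0(\Gamma,\mathfrak g\otimes\mathrm{or})=0,\]
and Poincar\'e duality gives $H^2(\Gamma,\mathfrak g)=0$. The equivariant cochain complex of the tiling by triangles has terms of dimensions $3$, $12$ and $8$. Hence $\dim H^1(\Gamma,\mathfrak g)=1$.

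By the theorem of Donaldson and Corlette \cite{Don,Cor}, the irreducible representation $\rho_t$ has a unique equivariant harmonic map, which minimizes the energy; see \cite{ALS} for orbifolds. Its Jacobi operator is invertible because $H^0(\Gamma,\mathfrak g)=0$. By the implicit function theorem, the harmonic map and $e(t)$ depend smoothly on $t$.

We work equivariantly on a closed oriented surface covering $\bH^2/\Gamma$. The harmonic map is a metric on the flat bundle. It splits the flat connection as $\mathsf D=\nabla+\Psi$, with $\nabla$ orthogonal and $\Psi$ symmetric. Flatness and harmonicity give
\[d^\nabla\Psi=0,\qquad d^\nabla{*\Psi}=0,\]
and $e(t)$ is a fixed positive multiple of $\int|\Psi|^2$.

Identify the metric bundles for nearby $t$, and let $\beta$ be the $t$-derivative of $\mathsf D$. Its class spans $H^1(\Gamma,\mathfrak g)$, because $dx/dt\ne0$. The form $*\Psi$ is $\mathsf D$-closed and defines a class in $H^1(\Gamma,\mathfrak g\otimes\mathrm{or})$. The derivative $e'(t)$ is a non-zero multiple of $\int\tr(\beta\wedge*\Psi)$.

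Suppose that $e'(t)=0$. By Poincar\'e duality, $*\Psi=\mathsf D\varphi$ for a section $\varphi$ of $\mathfrak g\otimes\mathrm{or}$. Split $\varphi=\varphi_k+\varphi_p$ into its skew and symmetric parts. Integration by parts gives
\[\langle*\Psi,\mathsf D\varphi_p\rangle_{L^2}=0,\qquad\langle\mathsf D\varphi_k,\mathsf D\varphi_p\rangle_{L^2}=0,\]
the first from $d^\nabla\Psi=0$ and the second from $d^\nabla{*\Psi}=0$. So $\mathsf D\varphi_p=0$. The equation $*\Psi=\mathsf D\varphi_k$ then splits into
\[\nabla\varphi_k=0,\qquad[\Psi,\varphi_k]=*\Psi.\]

In particular $(\operatorname{ad}\varphi_k)^2\Psi=-\Psi$. Therefore $\exp(\pi\varphi_k)$ conjugates $\nabla+\Psi$ to the dual connection $\nabla-\Psi$. This gauge transformation is invariant under the orientation preserving subgroup of $\Gamma$, so $\rho_t$ is self-dual on that subgroup. Thus
\[0=\tr\rho_t(\kappa^2)-\tr\rho_t(\kappa^{-2})=(x-y)(x+y+2).\]
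By Fact \ref{fact}(ii) this is impossible for $1<t<\tred$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Passing to the dual preserves $N$, so we may assume $t\ge1$. At $t=1$ the Cartan matrix is symmetric, and it is positive definite by \eqref{eq:y} and Fact \ref{fact}(ii). So $\rho_1$ is orthogonal and $e(1)=0$. By upper semicontinuity $e(t)\to0$ as $t\to1$. Lemma \ref{lem:crit} then shows that $e$ is strictly increasing on $[1,\tred)$.

The semisimple representation $\rho_{\mathrm{red}}$ is a limit of conjugates of $\rho_{\tred}$. Using upper semicontinuity twice, we get
\[\lim_{t\uparrow\tred}e(t)\le e(\tred)\le e(\rho_{\mathrm{red}})\le1.\]
So $e(t)<1$ on $[1,\tred)$, and Lemma \ref{lem:katok} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:temp}]
The representation is Anosov and faithful by Fact \ref{fact}, and Zariski dense by Lemma \ref{lem:zariski}. The function $\log N$ is the half sum of the positive roots, evaluated on the Cartan projection. By \cite[Section 1]{LWW}, a discrete subgroup $\Lambda<\SL(3,\R)$ is therefore tempered if and only if $\sum_{g\in\Lambda}N(g)^{-s}$ converges for all $s>1$. By Theorem \ref{thm:lower}, the series diverges for some $s>1$.
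\end{proof}

\section{A large semigroup}\label{sec:semigroup}

From now on $\Gamma$ and $\rho$ are as in Theorem \ref{thm:upper}, and we assume for contradiction that $\delta=\delta(\rho)>1$. Norm balls in a discrete linear group grow at most polynomially, so $\delta<\infty$. We identify elements of $\Gamma$ with their matrices.

Let $\tau\in\Gamma$ be irrational. By discreteness, its non-real eigenvalues do not have modulus $1$. After conjugating, and inverting $\tau$ if necessary, we have
\[\tau=\mu R_\theta\oplus\mu^{-2},\qquad\mu>1,\]
where $R_\theta$ is a plane rotation and $\theta\notin\pi\mathbb Q$.

Let $\tau_\pm\in S^1=\partial\bH^2$ be the attracting and repelling points of $\tau$. Choose disjoint closed arcs $I^\pm$ around them with $\tau^{\pm1}I^\pm\subset I^\pm$. For $\gamma\in\Gamma$ put
\[J^+(\gamma)=\gamma(S^1\setminus I^-),\qquad J^-(\gamma)=\gamma^{-1}(S^1\setminus I^+).\]
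Note that $J^+(\gamma)\subset I^+$ if and only if $J^-(\gamma)\subset I^-$.

When it exists, we write $g=L(g)D(g)U(g)$ for the decomposition of $g$ into lower unipotent, diagonal and upper unipotent factors. The diagonal entries are $d_1(g),d_2(g),d_3(g)$.

Fix a sufficiently small absolute constant $\eta>0$, and let $\eps>0$ be small in terms of $\delta$. Constants in $O(\eta)$ are absolute, and those in $O(\eps)$ depend only on $\delta$. Other constants may depend on the set $A$ constructed next.

\subsection{The alphabet}

\begin{Lem}\label{lem:alphabet}
There are arbitrarily large $\lambda$ for which some finite set $A\subset\Gamma$ satisfies:
\begin{enumerate}
\item $|A|\ge e^{2(\delta-\eps)\lambda}$;
\item for $a\in A$, the matrices $L(a)^{\pm1}$ and $U(a)^{\pm1}$ are within $\eta$ of $1$, and $\log|d_1/d_2|$ and $\log|d_2/d_3|$ are within $\eps\lambda/2$ of $\lambda$;
\item the arcs $J^+(a)$, $a\in A$, are pairwise disjoint and lie in $I^+$, and the arcs $J^-(a)$ are pairwise disjoint and lie in $I^-$.
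\end{enumerate}
\end{Lem}

\begin{proof}
Along a sequence $R\to\infty$ there are sets $S\subset\Gamma$ with $|S|\ge R^{\delta-\eps/2}$ on which $N\le R$ and $|g|=O(\log R)$. We refine $S$ by the pigeonhole principle, at the cost of a factor $R^{o(1)}$, and pass to subsequences.

In this way we arrange that $|g|$, $\log\|g\|$ and $\log\|g^{-1}\|$ vary by at most $1$ on $S$. Let $\lambda$ be a value of $\log N$ on $S$. Then $\lambda\le\log R$, and $\lambda\to\infty$ by discreteness. We also arrange that, uniformly on $S$,
\[g/\|g\|\to P,\qquad g^{-1}/\|g^{-1}\|\to Q,\qquad g^{-1}o\to\beta_0\in S^1.\]

Stabilizers of points of $S^1$ are virtually cyclic. So a non-empty Zariski open condition can be met in $\Gamma$ while avoiding a coset of such a stabilizer. Choose $u\in\Gamma$ with $Pu^{\pm1}Q\ne0$ and $u\beta_0\ne\beta_0$.

For $g,h\in S$, both $guh^{-1}$ and its inverse have norm comparable to $e^\lambda$. Its singular values are therefore comparable to $e^\lambda,1,e^{-\lambda}$. Moreover $go$ is at bounded distance from the segment $[o,guh^{-1}o]$. Since $|g|$ is known up to $1$, the product determines $g$ up to boundedly many choices. We obtain a set $S'$ of at least $c|S|^2$ such products, on which $|\cdot|$ is constant up to $O(1)$.

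Write $g\in S'$ as $g=k\,d\,k'$, with $k,k'$ orthogonal and $d$ the diagonal matrix of singular values. Refining again, we may assume
\[k\to k_\infty,\qquad k'\to k'_\infty,\qquad go\to\beta,\qquad g^{-1}o\to\beta'.\]
Choose $v\in\Gamma$ with $e_3\notin vk_\infty\langle e_1,e_2\rangle$ and $v\beta\ne\tau_-$. As $j\to\infty$, the planes $\tau^jvk_\infty\langle e_1,e_2\rangle$ converge to $\langle e_1,e_2\rangle$. The points $[\tau^jvk_\infty e_1]$ accumulate at $[e_1]$, because $\theta$ is irrational. So some $w=\tau^jv$ satisfies
\[w\beta\in\operatorname{int}I^+,\qquad wk_\infty=L_1B_1,\]
with $B_1$ upper triangular and $L_1$ lower unipotent within $\eta/4$ of $1$. The transposed argument gives $w'\in\Gamma$ with
\[w'^{-1}\beta'\in\operatorname{int}I^-,\qquad k'_\infty w'=B_2U_2,\]
with $B_2$ lower triangular and $U_2$ upper unipotent within $\eta/4$ of $1$.

For large $R$, the matrices $wk$ and $k'w'$ have nearby decompositions. Both gaps of $d$ tend to infinity. So the unipotent factors of $B_1dB_2=d(d^{-1}B_1d)B_2$ tend to $1$, and its diagonal factor is comparable to $d$. Hence $a=wgw'$ satisfies (ii).

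Finally, $J^\pm(a)$ lies within $O(e^{-|a|})$ of the direction of $a^{\pm1}o$, and so it lies in $I^\pm$. Since $|a|$ is constant up to $O(1)$, each of these arcs meets boundedly many others. A subset $A$ of definite proportion therefore satisfies (iii). It has at least $R^{2\delta-\eps-o(1)}$ elements, which gives (i).
\end{proof}

We fix such a set $A$ with $\lambda$ large, and identify words in $A$ with their products. By (iii), the arcs $J^+(h)$ of words of a given length are pairwise disjoint and lie in $I^+$. The same holds for $J^-(h)$ and $I^-$.

If $U(g)L(h)=L''D''U''$, then
\begin{equation}\label{eq:product}
\begin{aligned}
L(gh)&=L(g)\,D(g)L''D(g)^{-1},\\
D(gh)&=D(g)D''D(h),\\
U(gh)&=D(h)^{-1}U''D(h)\,U(h).
\end{aligned}
\end{equation}
Induction and summation of a geometric series show that every word $h$ of length $m$ satisfies $L(h),U(h)=1+O(\eta)$ and
\begin{equation}\label{eq:gaps}
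e^{-(1+\eps)\lambda m}\le|d_2/d_1|,\ |d_3/d_2|\le e^{-(1-\eps)\lambda m}.
\end{equation}

For a right-infinite word $\omega$, the matrices $L(h)$ of its prefixes converge to a matrix $L(\omega)$. Likewise a left-infinite word $\omega'$ has a matrix $U(\omega')$. If $h$ is a prefix of $\omega$ and $g$ is a suffix of $\omega'$, then
\begin{equation}\label{eq:tail}
L(\omega)=L(h)D(h)L''D(h)^{-1},\qquad U(\omega')=D(g)^{-1}U''D(g)U(g),
\end{equation}
for some unipotent $L'',U''=1+O(\eta)$. In particular, truncating at length $m$ changes $L(\omega)$ or $U(\omega')$ by $O(e^{-(1-\eps)\lambda m})$.

\subsection{Limit measures}

Choose the letters of $\omega$ and $\omega'$ independently and uniformly. Let $\nu$ and $\sigma$ be the laws of
\[p(\omega)=L(\omega)e_1\in\{1\}\times\R^2\qquad\text{and}\qquad U(\omega')^{-1}e_3\in\R^2\times\{1\}.\]
We view both as measures on $\R^2$, supported within $O(\eta)$ of the origin. A word $h$ acts projectively, with $h\cdot p(\omega)=p(h\omega)$.

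The properties in Lemma \ref{lem:alphabet} have two symmetries. Replace $A$ by $A^{-1}$ and exchange $I^\pm$. Then replace $\rho$ either by $\rho^{-T}$ or by its conjugate under reversal of the basis. The first operation transposes the letters, and the second exchanges $\nu$ and $\sigma$. Neither changes $\delta$. We do not use $\tau$ again until Section \ref{sec:fold}, so the results before that section also hold after these operations.

Recall that the Riesz energy of a measure on $\R^2$ is, for $0<s<2$,
\[I_s(\nu)=\iint|p-q|^{-s}\,d\nu(p)\,d\nu(q)=c_s\int|\hat\nu(\xi)|^2|\xi|^{s-2}\,d\xi.\]

\begin{Lem}\label{lem:riesz}
Fix $1<s<\min(\delta,2)$. If $\eps$ is small, then $I_s(\nu)$ and $I_s(\sigma)$ are finite.
\end{Lem}

\begin{proof}
By symmetry it is enough to treat $\nu$. Suppose that $\omega$ and $\tilde\omega$ have different first letters and that $|p(\omega)-p(\tilde\omega)|\le e^{-\lambda m}$. Let $h,\tilde h$ be their prefixes of length $m\geq2$.

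The lower unipotent matrix $X=L(h)^{-1}L(\tilde h)$ is bounded, and $X_{21}$ and $X_{31}$ are $O(e^{-(1-\eps)\lambda m})$. By \eqref{eq:gaps}, the entries of $D(h)^{-1}XD(\tilde h)$ are at most $Ce^{(1+O(\eps))\lambda m}$. The same holds with $h$ and $\tilde h$ exchanged. So
\[N(h^{-1}\tilde h)\le Ce^{(2+O(\eps))\lambda m}.\]
Also $|h^{-1}\tilde h|=O(m)$. By the definition of $\delta$, there are at most $Ce^{(2\delta+O(\eps))\lambda m}$ such group elements.

Each of them comes from at most $|A|^2$ pairs. Indeed, write $h=ah_1$. The arc $\tilde hI^+$ is disjoint from $J^+(a)$, so $h^{-1}\tilde hI^+\subset J^-(h_1)$. This determines $h_1$. In the same way, the inverse element determines $\tilde h$ up to its first letter.

The probability of our event is therefore at most
\[Ce^{(2\delta+O(\eps))\lambda m}|A|^{-2m}\le Ce^{-(2\delta-O(\eps))\lambda m}.\]
So pairs with different first letters contribute a finite amount to $I_s(\nu)$.

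A common prefix of length $k$ has probability $|A|^{-k}$. By \eqref{eq:gaps}, it divides distances by at most $Ce^{2(1+\eps)\lambda k}$. Hence
\[I_s(\nu)\le C\sum_{k\ge0}e^{-2(\delta-\eps)\lambda k}\,e^{2s(1+\eps)\lambda k},\]
which is finite for small $\eps$.
\end{proof}

\section{Projections}\label{sec:proj}

Let $\mathcal U$ be the compact set of upper unipotent matrices whose off-diagonal entries have modulus at most $1/10$. For $U\in\mathcal U$ and $p=(1,x,y)$ near $e_1$, put
\[F_U(p)=\frac{(Up)_2}{(Up)_1}.\]
This is a coordinate for the radial projection from the point $[U^{-1}e_3]$.

\begin{Prop}\label{prop:ac}
For every $U\in\mathcal U$, the measure $(F_U)_*\nu$ has a density. This density depends continuously on $U$ in $L^1(\R)$.
\end{Prop}

We first prove an averaged estimate. Let $\nu_R$ be the convolution of $\nu$ with a fixed smooth, compactly supported probability density, rescaled to width $R$.

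\begin{Lem}\label{lem:average}
For small $R$, the total variation norm satisfies
\[\mathbb E\,\big\|(F_{U(\omega')})_*(\nu-\nu_R)\big\|\le CR^{(s-1)/2}.\]
\end{Lem}

\begin{proof}
Let $\phi$ be a smooth function supported in $[-\frac1{10},\frac1{10}]^2$. Put
\[\mathcal R\phi(a,b)=\int\phi(a+by,y)\,dy,\qquad\|\phi\|_*^2=\int|\hat\phi(\xi)|^2|\xi|^{-1}\,d\xi.\]
By Plancherel's theorem, $\|\mathcal R\phi\|_{L^2(\R\times[-1,1])}\le C\|\phi\|_*$. For functions with this support, $\|\cdot\|_*$ is equivalent to the $H^{-1/2}$ norm. Hence $\|y\phi\|_*\le C\|\phi\|_*$.

Write $U(\omega')^{-1}e_3=(-u,-v,1)$. The fibres of $F_{U(\omega')}$ are the lines $x=a+(ua-v)y$. In the coordinate $a$, the projection of $\phi$ is supported in $[-1,1]$ and has density
\[\mathcal R\phi(a,ua-v)+u\,\mathcal R(y\phi)(a,ua-v).\]

Now take $a$ uniformly distributed in $[-1,1]$, independently of $\omega'$. By Plancherel's theorem again, the law of $(a,ua-v)$ has a density whose squared $L^2$ norm is at most $CI_1(\sigma)<\infty$. The Cauchy--Schwarz inequality gives
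\[\mathbb E\,\|(F_{U(\omega')})_*\phi\|\le C\|\phi\|_*.\]

Apply this to $\phi=\nu_{R'}-\nu_R$ with $R'<R$. We have
\[\|\phi\|_*^2\le C\int|\hat\nu(\xi)|^2\min(1,R|\xi|)^2|\xi|^{-1}\,d\xi\le CR^{s-1}I_s(\nu).\]
Let $R'\to0$, and use lower semicontinuity of the total variation together with Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ac}]
Let $\psi$ be a smooth, compactly supported probability density on $\R$, and put $\psi_r(z)=\psi(z/r)/r$. For a function $F$ on the support of $\nu$, define
\[W(F,r)=\big\|(F_*\nu)*(\psi_r-\psi_{r/2})\big\|_{L^1}.\]
This quantity satisfies
\[|W(F,r)-W(F',r)|\le C\|F-F'\|_\infty/r.\]
We claim that $W(F_U,r)\le Cr^c$ for some $c>0$, uniformly in $U\in\mathcal U$.

Given a small $r$, choose $m$ with $e^{-3\lambda m/2}$ comparable to $r$. Let $h$ be the suffix of length $m$ of $\omega'$. Applying \eqref{eq:product} to the product $Uh$ gives
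\[F_U(h\cdot p)=b_h+a_hF_{U_h}(p),\]
where $b_h$ is a constant, $|a_h|$ is comparable to $|d_2(h)/d_1(h)|$, and
\[U_h=U(h)+O(e^{-(1-\eps)\lambda m})=U(\omega')+O(e^{-(1-\eps)\lambda m}).\]
Put $r_h=r/|a_h|$. By \eqref{eq:gaps},
\[C^{-1}e^{-(1/2+\eps)\lambda m}\le r_h\le Ce^{-(1/2-\eps)\lambda m}.\]
Since $\nu=\mathbb E\,h_*\nu$, the triangle inequality and rescaling give
\[W(F_U,r)\le\mathbb E\,W(F_{U_h},r_h)\le\mathbb E\,W(F_{U(\omega')},r_h)+Ce^{-(1/2-2\eps)\lambda m}.\]

Take $R=e^{-\lambda m/4}$. The density of $\nu_R$ has gradient of $L^1$ norm $O(1/R)$. So the derivative of the density of $(F_{U(\omega')})_*\nu_R$ also has $L^1$ norm $O(1/R)$. Hence
\[W(F_{U(\omega')},r_h)\le2\big\|(F_{U(\omega')})_*(\nu-\nu_R)\big\|+Cr_h/R.\]
Lemma \ref{lem:average} now proves the claim.

By the claim, the functions $((F_U)_*\nu)*\psi_{2^{-j}}$ converge in $L^1$, uniformly in $U$. Each of them depends continuously on $U$, and their limit is the density of $(F_U)_*\nu$.
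\end{proof}

\section{Folding}\label{sec:fold}

We now construct many elements whose two largest singular values are comparable. Put $K=C_0e^{4\lambda}$, where $C_0$ is a sufficiently large absolute constant. Let $\mathcal K$ be the compact set of triples $(L,Z,U)$ such that
\[L=\begin{pmatrix}1_2&0\\l&1\end{pmatrix},\qquad U=\begin{pmatrix}1_2&u\\0&1\end{pmatrix},\qquad|l|,|u|\le\tfrac1{10},\]
and $Z\in\mathrm{GL}(2,\R)$ satisfies $\|Z\|=1$ and $\|Z^{-1}\|\le K$.

A triple determines the rank two matrix $Y=L(Z\oplus0)U$. Left multiplication of $Y$ by $\tau/\mu$ corresponds to the map
\[(L,Z,U)\mapsto(\tau L\tau^{-1},R_\theta Z,U),\]
which sends $\mathcal K$ into itself.

\subsection{Overlaps}

Write $p=L(\omega)e_1$ and $\ell=e_1^TU(\omega')$. These are an independent random column and row.

\begin{Lem}\label{lem:overlap}
There are $n_1$ and $c,r_0>0$ with the following property. For every triple in $\mathcal K$ there is $0\le n\le n_1$ such that
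\[\mathbb P\big(|\ell\,(\tau/\mu)^nY\,p|\le r\big)\ge cr\qquad\text{for all }0<r\le r_0.\]
\end{Lem}

\begin{proof}
Let $\vartheta\in\R/\pi\mathbb Z$ be the direction of $Z$ applied to the first two coordinates of $Up$. Let $\vartheta'$ be the direction of the kernel of the row formed by the first two coordinates of $\ell L$. Then
\[|\ell Yp|\le4\operatorname{dist}(\vartheta,\vartheta').\]
By Proposition \ref{prop:ac} and its transposed version, the independent variables $\vartheta,\vartheta'$ have densities $f,f'$. These depend continuously on the triple in $L^1$.

Put $\bar f=\min(f,1)$ and $\bar f'=\min(f',1)$, and define the continuous function $\Theta=\int\bar f\bar f'$ on $\mathcal K$. Translations act equicontinuously on compact subsets of $L^1$. So, uniformly on $\mathcal K$,
\[\mathbb P\big(\operatorname{dist}(\vartheta,\vartheta')\le r\big)\ge2r\big(\Theta-o(1)\big)\qquad\text{as }r\to0.\]

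The forward orbit of $(L,Z,U)$ under $\tau$ accumulates at $(1,R_\phi Z,U)$ for every angle $\phi$. Varying $\phi$ translates $f$ and fixes $f'$. The mean of $\Theta(1,R_\phi Z,U)$ over $\phi$ is therefore $\pi^{-1}\int\bar f\int\bar f'>0$. Hence $\Theta$ is positive somewhere on every forward orbit. By compactness, a uniform positive value is reached within a uniform number of steps.
\end{proof}

\subsection{Iteration}

Let $r>0$ be small. Call $M\in\Gamma$ \emph{balanced} if $J^+(M)\subset I^+$ and
\[M=b(M)\,L(Z\oplus z)U,\qquad b(M)>0,\quad(L,Z,U)\in\mathcal K,\quad|z|\le r.\]
Since $\det M=1$, we have
\begin{equation}\label{eq:b}
b(M)^{-3}\le|z|\le Kb(M)^{-3},\qquad N(M)\le Cb(M)^3.
\end{equation}
Large powers of $\tau$ are balanced. If $M$ is balanced, then so is $\tau^nM$ for every $n\ge0$.

\begin{Lem}\label{lem:step}
Let $r$ be sufficiently small and let $M$ be balanced. There are $0\le n\le n_1$ and at least $r^{1-4\delta+O(\eps)}$ pairs of words $(g,h)$, of lengths $O(\log\frac1r)$, for which $M'=g\tau^nMh$ is balanced and
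\[b(M')=b(M)\,r^{-1+O(\eps)}.\]
Moreover, $J^+(M')\subset J^+(g)$ and $J^-(M')\subset J^-(h)$.
\end{Lem}

\begin{proof}
Take $n$ from Lemma \ref{lem:overlap}. Put $M_1=\tau^nM$ and
\[X=b(M_1)^{-1}\,U(\omega')\,M_1\,L(\omega).\]
The entries of $X$ are bounded by an absolute constant. Its upper left $2\times2$ minor has modulus at least $1/(2K)$ when $r$ is small. With probability at least $cr$ we have $|X_{11}|\le2r$. On this event, $|X_{12}|$ and $|X_{21}|$ are bounded below by a constant times $1/K$.

On this event, let $h$ be the shortest prefix of $\omega$ and let $g$ be the shortest suffix of $\omega'$ such that
\[|X_{12}\,d_2(h)/d_1(h)|\le r,\qquad|X_{21}\,d_2(g)/d_1(g)|\le r.\]
By minimality, both quantities are at least $e^{-2\lambda}r$. By \eqref{eq:gaps}, both words have length $(1+O(\eps))\lambda^{-1}\log\frac1r$. Consequently
\[|d_1(g)|,\ |d_1(h)|=r^{-1+O(\eps)},\]
and each pair $(g,h)$ defines a cylinder of probability at most $r^{4\delta-O(\eps)}$. These cylinders cover an event of probability at least $cr$. This gives the stated number of pairs.

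By \eqref{eq:tail},
\[gM_1h=b(M_1)\,d_1(g)\,d_1(h)\,r\cdot PTQ,\qquad T=\frac{D(g)XD(h)}{d_1(g)\,d_1(h)\,r},\]
where $P=L(g)U''^{-1}$ and $Q=L''^{-1}U(h)$ are $1+O(\eta)$. We have
\[|T_{11}|\le2,\qquad e^{-2\lambda}\le|T_{12}|,\,|T_{21}|\le1.\]
By \eqref{eq:gaps}, all other entries of $T$ tend to $0$ uniformly as $r\to0$.

Thus $PTQ=P(T_0\oplus0)Q+o(1)$, where $T_0$ is bounded by an absolute constant and $|\det T_0|\ge e^{-4\lambda}$. The block decomposition of $P(T_0\oplus0)Q$ has $l,u=O(\eta)$. The condition number of its $2\times2$ block is at most an absolute constant times $e^{4\lambda}$. For $C_0$ large and $r$ small, the triple of $M'$ therefore lies in $\mathcal K$, and
\[b(M')=b(M)\,r^{-1+O(\eps)}.\]
By \eqref{eq:b}, the entry $z$ for $M'$ is smaller in modulus than the one for $M$.

Finally, each of $h$, $M$ and $\tau^n$ maps $I^+$ into itself, and $J^+(h)\subset I^+$. So $J^+(M')\subset gI^+\subset J^+(g)\subset I^+$. In the same way $J^-(M')\subset J^-(h)$.
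\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix a sufficiently small $r$. Let $\mathcal M_0$ consist of one balanced power of $\tau$. Let $\mathcal M_{j+1}$ be the set of all elements obtained from $\mathcal M_j$ by Lemma \ref{lem:step}.

The arcs of words of a given length are disjoint. So an element $M'=g\tau^nMh$, together with $n$ and the lengths of $g$ and $h$, determines $g$, $h$ and $M$. Each element of $\mathcal M_{j+1}$ thus arises in at most $C\log^2\frac1r\le r^{-\eps}$ ways. It follows that
\[|\mathcal M_j|\ge r^{-(4\delta-1-O(\eps))j}.\]
By \eqref{eq:b}, every $M\in\mathcal M_j$ satisfies
\[N(M)\le C_r\,r^{-(3+O(\eps))j},\qquad|M|\le C_r(j+1).\]
Letting $j\to\infty$, the definition of $\delta$ gives
\[\delta\ge\frac{4\delta-1-O(\eps)}{3+O(\eps)}.\]
The implied constants depend only on $\delta$, and $\eps$ is arbitrarily small. Hence $3\delta\ge4\delta-1$. This contradicts $\delta>1$.
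\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t$ be the parameter of $\rho$. Assume (iii). By Fact \ref{fact}(i),(ii), either $\rho$ is Anosov, or it is conjugate to $\rho_t$ with $t=\tc^{\pm1}$ and is then a limit of Anosov representations. So (iii) implies (ii). By Fact \ref{fact}(v), (ii) implies (i).

Now suppose that $\rho$ is discrete and faithful and that $\rho(\kappa)$ has non-real eigenvalues. Then $\rho$ is conjugate to $\rho_t$ with $\tc^{-1}<t<\tc$. Passing to the dual, we may assume $t\ge1$. By Proposition \ref{prop:irr}, we have $t>1$ and the image contains an irrational matrix. The image is Zariski dense by Lemma \ref{lem:zariski}. Theorem \ref{thm:upper} gives $\delta(\rho)\le1$, while Theorem \ref{thm:lower} gives $\delta(\rho)>1$. This contradiction shows that (i) implies (iii).

The last assertion follows because, by \cite[Theorem 1.2]{LLS}, the only other component containing Anosov representations is the Hitchin component, and it consists entirely of them.
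\end{proof}

\end{document}
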